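\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{imported}[theorem]{Imported Theorem}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\T}{\intercal}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\title{On the Bit Complexity of Small Block Krylov Methods:\\
Sparse SVD Faster than Matrix Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In exact arithmetic, Krylov methods with a small block size are very efficient
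at computing singular vectors of sparse matrices. Once the cost of numerical
precision is counted, the known advantage disappears. To our knowledge, the best
bit complexity for the SVD of a sparse $n\times n$ matrix, or even for its
singular values alone to accuracy $1/\poly(n)$, has been the $\tilde O(n^\omega)$
bound for dense matrices.

We break this barrier. For a symmetric matrix with $n\le N\le n^{\omega-1}$
nonzero entries, we compute all eigenvalues and all eigenvectors, to backward
error $1/\poly(n)$, in $\tilde O(n^2N^{(\omega-2)/(\omega-1)})$ bit operations.
The same bound holds for the SVD. For $N=O(n)$ it is $O(n^{2.271})$, and it is
polynomially smaller than $n^\omega$ for every $\omega>2$. No assumption is made
on gaps or conditioning. The bound equals the one obtained by Peng and Vempala
and by Nie for solving a single sparse linear system. We also obtain faster
algorithms for spectral norm low-rank approximation of sparse matrices.

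The proof rests on two ideas. First, one high precision linear solve yields a
starting block whose Krylov subspace contains a basis for each of many slices of
the spectrum. Second, a random starting block that can be applied in nearly
linear time is almost as good as the best dense starting block.
\end{abstract}

\section{Introduction}

Krylov methods compute eigenvectors, singular vectors and low-rank approximations
by multiplying a matrix $A$ repeatedly against a starting block. Their cost is
usually measured in matrix-vector products, and this measure is now well
understood. Block size $k$ gives a near-optimal rank-$k$ approximation with
$\tilde O(k/\sqrt\varepsilon)$ products \cite{MM15}. Meyer, Musco and Musco
\cite{MMM24} showed that a single starting vector does as well, up to a logarithm
of the singular value gaps. Chen et al.\ \cite{CEMMR26} extended this to every
block size in between. For lower bounds, see \cite{BN23,Z+26}.

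The reason to count products is that they are cheap when $A$ is sparse. This paper
asks whether sparsity still helps when every bit operation is counted and many
singular vectors are wanted.

\subsection{Matrix-vector products versus running time}

Let $A$ be symmetric and $n\times n$, with $N\geq n$ nonzero entries. In exact
arithmetic, which is the model of \cite{MMM24}, single vector Lanczos reduces $A$
to tridiagonal form in $O(Nn)$ operations. In finite precision its basis loses
orthogonality. The experiments in \cite{MMM24} show that this affects small
blocks far more than large ones, and that paper leaves a theory of the effect
open.

There are two standard remedies. One is to reorthogonalize, which is a dense
$n\times n$ computation. The other is to compute with numbers of about $n$ bits,
which costs about $Nn^2$. Neither improves on ignoring sparsity and running a
dense eigensolver in $\tilde O(n^\omega)$ bit operations \cite{BGKS23,Shah24},
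where $\omega$ is the exponent of matrix multiplication. Polynomial filtering
does exploit sparsity, but its cost is polynomial in the inverse accuracy or the
inverse gaps.

Sparse linear systems faced the same barrier until Peng and Vempala \cite{PV21}
broke it with a block Krylov method. Nie \cite{Nie22} improved their bound to
$\tilde O(n^{(3\omega-4)/(\omega-1)})$ for $N=O(n)$. These algorithms output one
vector. An eigendecomposition consists of $n$ vectors, each associated with a
different unknown shift.

\subsection{Main contribution: intermediate block sizes beat matrix multiplication}

We study the following question.
\begin{quote}
\emph{Can a sparse matrix be diagonalized to high accuracy in less time than it
takes to multiply two dense matrices?}
\end{quote}
The answer is yes, and all that is needed is a fast way to apply the matrix.

\begin{definition}[Product cost]
A matrix $A\in\R^{n\times d}$ with $\|A\|\le1$ has \emph{product cost}
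$N\ge n+d$ if, for every $B$, the products of $A$ and $A^\T$ with a $B$-bit vector
of norm at most $1$ can be computed to error $2^{-B}$ in $NB\polylog(NB)$ bit
operations.
\end{definition}

A sparse matrix has product cost $\nnz(A)+n+d$. An $n\times n$ Toeplitz or Hankel
matrix has product cost $O(n)$. Throughout, $\omega\in(2,3)$ is any constant larger
than the matrix multiplication exponent, $\eta$ is the target accuracy, and
$O^*(\cdot)$ hides a fixed power of $\log(N/\eta)$.

\begin{theorem}\label{thm:main}
Let $A\in\R^{n\times n}$ be symmetric, with $\|A\|\le1$ and product cost $N$. For
every $\eta\in(0,\frac12)$ and every integer $1\le m\le n$, a randomized algorithm
uses
\[
O^*\big(Nnm+n^\omega m^{2-\omega}\big)
\]
bit operations and returns $U\in\R^{n\times n}$ and a real diagonal $\Lambda$ such
that, with probability at least $1-\eta$,
\[
\|A-U\Lambda U^\T\|\le\eta\qquad\text{and}\qquad\|U^\T U-I\|\le\eta .
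\]
If $N\le n^{\omega-1}$, then $m=\lceil n/N^{1/(\omega-1)}\rceil$ gives
$O^*(n^2N^{(\omega-2)/(\omega-1)})$ bit operations.
\end{theorem}

This is polynomially faster than $n^\omega$ whenever $N\le n^{\omega-1-c}$ for a
constant $c>0$. With $\omega=2.3714$ \cite{ADVXXZ25}, $N=O(n)$ and
$\eta=1/\poly(n)$, the bound is $O(n^{2.271})$. Any improvement to $\omega$ carries
over.

\medskip\noindent\textbf{Remark.}
The algorithm uses block size $O^*(n/m)$ and numbers of $O^*(m)$ bits. Thus block
size and precision can be traded for each other, with their product fixed at
$O^*(n)$. Small blocks pay for long numbers, large blocks pay for dense linear
algebra, and the best choice is strictly in between. The result is asymptotic. We
have not optimized the logarithmic factors, we make no claim of practicality, and
we do not analyze the three-term Lanczos recurrence itself.

\medskip
To describe the approach, let $s=\lceil n/m\rceil$. We cut the spectrum into about
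$m$ slices with $O(s)$ eigenvalues each. Given the projection of a random block
$X$ onto each slice, what remains is a set of small dense problems, of total cost
$m^2s^\omega\approx n^\omega m^{2-\omega}$. Each projection is well approximated by
a rational function $p_j(A)d_j(A)^{-1}X$ of low degree. However, a block Krylov
solver in the style of \cite{PV21} spends $m^2s^\omega$ on one such function. For
all $m$ slices this is $m^3s^\omega$, which exceeds $n^\omega$.

Instead we solve one system, whose matrix is the product of all the denominators:
\begin{equation}\label{eq:key}
Y=\prod_l d_l(A)^{-1}X,
\qquad\text{so that}\qquad
p_j(A)d_j(A)^{-1}X=p_j(A)\prod_{l\ne j}d_l(A)\,Y .
\end{equation}
Every projection now lies in the polynomial Krylov subspace of $Y$, and can be
reached by sparse products alone. The combined system has condition number
exponential in $m$. This would normally rule it out, but the block Krylov solver
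already needs about $m$ bits, so the additional cost is only polylogarithmic.
Algorithm~\ref{alg:main} summarizes the method.

\begin{algorithm}[t]
\caption{Sparse eigendecomposition}\label{alg:main}
\begin{algorithmic}[1]
\STATE Add a small random diagonal matrix to $A$. Draw a random sign matrix $X$
with $O^*(s)$ columns. Start with the single interval $[-1,1]$.
\WHILE{some intervals contain many eigenvalues, as estimated from the projections of $X$}
\STATE Bisect all of them. Project $X$ onto all the new intervals with one solve,
using \eqref{eq:key}.
\ENDWHILE
\STATE For each interval, orthonormalize the projection of $X$ and diagonalize $A$
on its span.
\end{algorithmic}
\end{algorithm}

\subsection{Results and Paper Organization}

Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, with three supporting
lemmas deferred to the appendices. We also obtain the following.

\medskip\noindent\textbf{Fast starting blocks, Section~\ref{sec:technical}.}
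The solver needs a starting block that can be applied quickly and whose Krylov
matrix is not too ill-conditioned. We give a general way to obtain one from any
single good dense block. With it, the proof needs none of the random Krylov matrix
bounds of \cite{PV21,Nie22,CEMMR26}.

\medskip\noindent\textbf{Singular value decomposition, Section~\ref{sec:svd}.}
The bound of Theorem~\ref{thm:main} holds for the SVD of a rectangular matrix. It
therefore gives the best rank-$k$ approximations for all $k$ at once.

\medskip\noindent\textbf{Low-rank approximation, Section~\ref{sec:lra}.}
For constant $\varepsilon$, a $(1+\varepsilon)$-optimal rank-$k$ approximation in
the spectral norm takes $Nk+k^2N^{(\omega-2)/(\omega-1)}$ bit operations, up to
logarithmic factors. The standard block method takes $Nk+nk^{\omega-1}$.

\subsection{Related Work}

Combining a structured starting block with a structured solver is due to Eberly et
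al.\ \cite{EGGSV06} over finite fields. The version with $\tilde O(m)$-bit real
arithmetic, and the resulting balance between the two terms of
Theorem~\ref{thm:main}, come from \cite{PV21,Nie22}. Exact methods compute the
characteristic polynomial of an integer matrix, but are slower than $n^\omega$
\cite{KV05}. Musco et al.\ \cite{MNSUW18} approximate spectral sums faster than
$n^\omega$ with a polynomial dependence on the inverse accuracy.

Several of our ingredients are classical. Rational filters applied to a random
block underlie contour integral eigensolvers \cite{SS03,Pol09}, and our filter is a
variant of Newman's \cite{New64}. Identity \eqref{eq:key} is the usual description
of a rational Krylov subspace \cite{Ruhe84}. What is new is its use to share one
high precision solve among all slices. Random switching networks are used as
preconditioners over finite fields in \cite{CEKSTV02}, and Dao et al.\
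\cite{Dao20} show that such networks contain all sparse matrices. The recursion in
Appendix~\ref{app:cauchy} is a form of the Morf and Bitmead--Anderson algorithm
with the generators of Cardinal and of Jeannerod and Mouilleron \cite{JM10}. From
\cite{MMM24} we take the diagonal perturbation that separates eigenvalues, and the
use of Lagrange interpolation to certify a starting block.

\section{Notation}

We write $\|\cdot\|$ for the spectral or Euclidean norm, $\sigma_i(\cdot)$ for the
$i$th largest singular value, and $\ii=\sqrt{-1}$. Let
$\ell=\lceil\log_2(N/\eta)\rceil$ and $s=\lceil n/m\rceil$. For an interval $I$,
$P_I$ is the projector onto the eigenvectors of $A$ with eigenvalue in $I$, and
$n_I$ is its rank.

We count bit operations on a random access machine and use fixed point arithmetic.
Up to logarithmic factors, multiplying $b\times b$ matrices of $B$-bit numbers
costs $b^\omega B$, and a convolution of length $h$ costs $hB$.

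A \emph{Krylov step} either adds two blocks or maps a block $Y$ to $\pm(A-zI)Y$,
where $|z|\le m+1$. It enlarges norms and existing errors by a factor of at most
$m+2$. A computation with $O^*(m)$ steps therefore loses only $O^*(m)$ bits. We use
the following two facts repeatedly.

\begin{itemize}
\item[(F1)] On blocks with $O^*(s)$ columns and norm $2^{O^*(m)}$, a computation
with $O^*(m)$ Krylov steps can be carried out to any accuracy $2^{-O^*(m)}$ in
$O^*(m\cdot s\cdot Nm)=O^*(Nnm)$ bit operations.
\item[(F2)] Suppose that each of the polynomials $f_1,\dots,f_p$ can be applied in
$O^*(1)$ steps, where $p\le m$, and let $\hat f_j=\prod_{l\neq j}f_l$. Then all the
blocks $\hat f_j(A)Y$ can be computed in $O^*(m)$ steps in total. So can a sum
$\sum_j\hat f_j(A)Y_j$.
\end{itemize}
For (F2), split the indices into two halves, apply the product over one half to
$Y$, and recurse on the other half. For the sum, recurse first, multiply the result
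for each half by the product over the other half, and add. Each of the $O(\log p)$
levels takes $O^*(p)$ steps.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

By Appendix~\ref{app:perturb}, after a small random perturbation we may assume that
there is a known power of two $g=2^{-O(\ell)}$, $g<1$, such that
\begin{equation}\label{eq:generic}
\begin{gathered}
\|A\|<1,\qquad\text{any two eigenvalues differ by more than }g,\\
\text{every eigenvalue is at distance at least $g^2$ from $g\mathbb Z$.}
\end{gathered}
\end{equation}
Eigenvalues are counted with multiplicity, so they are all simple.

\subsection{One solve gives many spectral projections}

The main subroutine solves a system whose matrix is a polynomial in $A$. Its cost
is the same, up to logarithmic factors, for all degrees up to $O^*(m)$.

\begin{theorem}\label{thm:solve}
Assume \eqref{eq:generic}. After a random initialization that succeeds with
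probability at least $1-\eta/4$, the following holds. Let $q$ be any real
polynomial that can be applied in $O^*(m)$ Krylov steps and satisfies
$q\ge2^{-O^*(m)}$ on $[-1,1]$. Let $X$ be any sign matrix with $O^*(s)$ columns.
Then $q(A)^{-1}X$ can be computed to any accuracy $2^{-O^*(m)}$ in
$O^*(Nnm+m^2s^\omega)$ bit operations.
\end{theorem}

We prove this in Section~\ref{sec:technical}. First we show how it is used.

\begin{lemma}\label{lem:project}
In the setting of Theorem~\ref{thm:solve}, let $a_1,\dots,a_p\in g\mathbb Z\cap[-1,1]$
with $p\le m$. Then all the blocks $P_{[a_j,1]}X$ can be computed to any accuracy
$2^{-O(\ell)}$ in $O^*(Nnm+m^2s^\omega)$ bit operations in total.
\end{lemma}

\begin{proof}
Let $h=\log_2(1/g^2)$ and $r=O(\ell)$, and define
\[
f(x)=\prod_{j=0}^h(x+2^{-j})^r,\qquad d(x)=f(x)+f(-x).
\]
For $x\in[g^2,2]$ we have $|x-2^{-j}|\le x+2^{-j}$ for every $j$. For some $j$ we
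have $2^{-j}\le x\le2^{1-j}$, and then $|x-2^{-j}|\le\frac13(x+2^{-j})$. Hence
$|f(-x)|\le3^{-r}f(x)$, which gives
\[
\Big|\frac{f(x)}{d(x)}-\mathbf 1[x>0]\Big|\le2\cdot3^{-r}
\qquad\text{for } g^2\le|x|\le2 .
\]
By \eqref{eq:generic}, $f(A-a_jI)\,d(A-a_jI)^{-1}$ is within $2\cdot3^{-r}$ of
$P_{[a_j,1]}$.

The polynomial $d$ is even with nonnegative coefficients, so
$d\ge2f(0)=2^{-O(\ell^3)}$ on the real line. Both $f(A-a_jI)$ and $d(A-a_jI)$ can be
applied in $O(\ell^2)$ Krylov steps. Thus $q(x)=\prod_jd(x-a_j)$ satisfies the
hypotheses of Theorem~\ref{thm:solve}. Compute $Y=q(A)^{-1}X$, and then the blocks
\[
f(A-a_jI)\prod_{l\ne j}d(A-a_lI)\,Y=f(A-a_jI)\,d(A-a_jI)^{-1}X .
\]
By (F2) this takes $O^*(m)$ Krylov steps in total. These steps amplify the error in
$Y$ by at most $2^{O^*(m)}$, so the accuracy available from
Theorem~\ref{thm:solve} suffices. Their cost is given by (F1).
\end{proof}

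\subsection{Main Technical Analysis}\label{sec:technical}

To prove Theorem~\ref{thm:solve} we need a block Krylov basis of depth $m$ for all
of $\R^n$, with condition number $2^{O^*(m)}$. A dense Gaussian starting block is
too expensive, since multiplying it against this basis in $m$-bit arithmetic
already costs at least $n^\omega$ by known methods. We use the following family,
which is constructed in Appendix~\ref{app:network}.

\begin{lemma}\label{lem:network}
For $s\le n$ there is a family of $n\times s$ matrices $G(\xi)$, indexed by
$\xi\in[-1,1]^\nu$ with $\nu=O(n\log n)$, and a number $L=O(\log n)$, such that:
\begin{enumerate}
\item $G(\xi)$ and $G(\xi)^\T$ can be applied with $O(n\log n)$ arithmetic
operations, in $L$ stages of norm at most $2$. In particular $\|G(\xi)\|\le2^L$.
\item The entries of $G(\xi)$ are polynomials in $\xi$ of degree at most $L$.
\item The family contains every matrix with at most $2n$ nonzero entries, all in
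$[-1,1]$.
\end{enumerate}
\end{lemma}

A \emph{random fast block} is $G(\xi)$ with $\xi$ uniform on the cube. We analyze it
with the multivariate Remez inequality.

\begin{imported}[Brudnyi and Ganzburg \cite{BG73}]\label{imp:remez}
If $F$ is a real polynomial of degree at most $r$ and $\xi$ is uniform on
$[-1,1]^\nu$, then for every $\delta\in(0,1)$,
\[
\Pr\Big[\,|F(\xi)|<(\delta/4\nu)^r\max_{[-1,1]^\nu}|F|\,\Big]\le\delta .
\]
\end{imported}

The next lemma says that a few random fast blocks are nearly as good as the best
dense block, for any linear construction.

\begin{lemma}\label{lem:transfer}
Let $d,s\le n$, and let $\cK:\R^{n\times s}\to\C^{d\times p}$ be linear with
$\|\cK(G)\|\le\|G\|$. Suppose that $\sigma_d(\cK(G_0))\ge\sigma$ for some
$\sigma\in(0,1]$ and some $G_0$ with entries in $[-1,1]$. Let $G_1,\dots,G_t$ be
independent random fast blocks, where $t=\lfloor\log_2n\rfloor+1$. Then, with
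probability at least $1-\delta$,
\[
\sigma_d\big([\cK(G_1)\ \cdots\ \cK(G_t)]\big)\ \ge\
\sigma^{2t}\,2^{-O(\log^3(n/\delta))}.
\]
\end{lemma}

\begin{proof}
We show that each block covers half of the space left uncovered by the earlier ones.

\emph{One block.} Fix $W\in\C^{d\times D}$ with orthonormal columns, where $D\geq1$,
and let
\[
F(G)=\det\big(W^*\cK(G)\cK(G)^*W\big).
\]
This is a nonnegative real polynomial of degree at most $2D$ in the entries of $G$,
and $F(G_0)\ge\sigma^{2D}$. For a set $S$ of positions, let $G_0^S$ agree with $G_0$
on $S$ and vanish elsewhere. The map $S\mapsto F(G_0^S)$ is a multilinear polynomial
of degree at most $2D$ in the indicator vector of $S$. By M\"obius inversion,
\[
F(G_0)=\sum_{|S|\le2D}\ \sum_{S'\subseteq S}(-1)^{|S\setminus S'|}F(G_0^{S'}).
\]
The sum has at most $(ns+1)^{2D}2^{2D}\le(4n^2)^{2D}$ terms. So
$F(G_0^{S'})\ge(\sigma/4n^2)^{2D}$ for some $S'$ with $|S'|\le2D\le2n$.

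The matrix $G_0^{S'}$ belongs to the family of Lemma~\ref{lem:network}, and
$F(G(\xi))$ has degree at most $2DL$ in $\xi$. By Imported Theorem~\ref{imp:remez},
with probability at least $1-\delta/t$ a random fast block $G$ satisfies
\[
F(G)\ge\theta^{2D},\qquad\text{where }\
\theta=\frac{\sigma}{4n^2}\Big(\frac{\delta}{4\nu t}\Big)^L .
\]
The $D$ singular values of $W^*\cK(G)$ then have product at least $\theta^D$, and
each is at most $2^L$. So at least $D/2$ of them are at least $\tau=\theta^22^{-L}$.
Equivalently, the span of $W$ has a subspace $\mathcal W'$ of dimension at least
$D/2$ on which $\|\cK(G)^*w\|\ge\tau\|w\|$.

\emph{Many blocks.} Let $K_j=[\cK(G_1)\ \cdots\ \cK(G_j)]$ and
$\gamma_j=(\tau2^{-L}/3)^j$. Let $\mathcal V_j$ be the span of the eigenvectors of
$K_jK_j^*$ with eigenvalue at least $\gamma_j^2$, and let $D_j$ be its codimension.
Thus $D_0=d$. Condition on $G_1,\dots,G_j$. If $D_j=0$ then $D_{j+1}=0$. Otherwise
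apply the first part to $G_{j+1}$, with $W$ a basis for $\mathcal V_j^\perp$.

Let $x=v+w$ with $v\in\mathcal V_j$ and $w\in\mathcal W'$, and put
$y=\|K_{j+1}^*x\|$. Since $K_j^*v$ and $K_j^*w$ are orthogonal,
$y\ge\gamma_j\|v\|$. Also $y\ge\|\cK(G_{j+1})^*x\|\ge\tau\|w\|-2^L\|v\|$. Hence
\[
\|x\|\le\frac{y}{\gamma_j}+\frac1\tau\Big(y+\frac{2^Ly}{\gamma_j}\Big)
\le\frac{y}{\gamma_{j+1}} .
\]
By the Courant--Fischer theorem, $D_{j+1}\le D_j/2$. After $t$ blocks we have
$D_t=0$, and $\gamma_t$ satisfies the stated bound.
\end{proof}

We apply this to a Krylov matrix, written in a Lagrange basis. Define
\[
z_j=j-\ii,\qquad\psi(x)=\prod_{j=1}^m(x-z_j),\qquad\phi_j(x)=\frac{\psi(x)}{x-z_j},
\qquad K(G)=[\phi_1(A)G\ \cdots\ \phi_m(A)G].
\]
The columns of $K(G)$ span the complex block Krylov subspace of depth $m$.

\begin{lemma}\label{lem:krylov}
Assume \eqref{eq:generic}. Let $G=[G_1\ \cdots\ G_t]$ consist of $t$ independent
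random fast blocks, with their parameters rounded to $O^*(m)$ bits. Then
$\|K(G)\|\le2^{O^*(m)}$ and, with probability at least $1-\eta/4$,
$\sigma_n(K(G))\ge2^{-O^*(m)}$.
\end{lemma}

\begin{proof}
For any block $H$ we have $\|K(H)\|\le\sqrt m\,(m+2)^m\|H\|$. This gives the upper
bound. It also lets us normalize $K$ as in Lemma~\ref{lem:transfer}, at the cost of
a factor $2^{O^*(m)}$. It remains to exhibit one good block $G_0$.

Partition the eigenvectors of $A$ into $s$ groups of size at most $m$. Let the $i$th
column of $G_0$ be the sum of the unit eigenvectors in group $i$, divided by
$\sqrt m$. For an eigenvector $u$ in group $i$, let $f$ be the Lagrange interpolant,
of degree less than $m$, that equals $\sqrt m$ at the eigenvalue of $u$ and vanishes
at the other eigenvalues of the group. Then $f(A)$ maps the $i$th column to $u$.

Write $f=\sum_jc_j\phi_j$, where $c_j=f(z_j)/\phi_j(z_j)$. Since $|\phi_j(z_j)|\ge1$
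and the gaps exceed $g$, we have $|c_j|\le\sqrt m\,((m+2)/g)^m$. So every
eigenvector is a combination of the columns of $K(G_0)$ with coefficients of size
$2^{O^*(m)}$. Hence $\sigma_n(K(G_0))\ge2^{-O^*(m)}$.

Lemma~\ref{lem:transfer} now gives the lower bound before rounding. Rounding $\xi$
to sufficiently many bits, still $O^*(m)$, changes $K(G)$ by less than half of that
bound.
\end{proof}

The Lagrange basis gives the Gram matrix a structure that can be inverted quickly.
Let $J=\left[\begin{smallmatrix}0&I_b\\-I_b&0\end{smallmatrix}\right]$. For a matrix
$E$ with block rows $E_1,\dots,E_m\in\C^{b\times2b}$, let $\cM(E)$ be the Hermitian
matrix with blocks
\begin{equation}\label{eq:cauchy}
\cM(E)_{jl}=\frac{E_jJE_l^*}{j-l+2\ii}.
\end{equation}
The next lemma is proved in Appendix~\ref{app:cauchy}.

\begin{lemma}\label{lem:cauchy}
Let $\kappa\ge4mb$ and $Z\in\C^{mb\times b}$. Suppose that $\|E\|,\|Z\|\le\kappa$ and
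$\kappa^{-1}I\preceq\cM(E)\preceq\kappa I$. Then $\cM(E)^{-1}Z$ can be computed to
error $1/\kappa$ in $mb^\omega\log\kappa\cdot\polylog(mb\log\kappa)$ bit operations.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:solve}]
The initialization draws $G$ as in Lemma~\ref{lem:krylov}. It has $b=st=O^*(s)$
columns. Let $K=K(G)$ and $Q=q(A)$. The eigenvalues of $Q$ lie between
$2^{-O^*(m)}$ and $2^{O^*(m)}$.

\emph{Regularization.} The matrix $K$ has more columns than rows, so we regularize
with the matrix $R$ whose blocks are
\[
R_{jl}=\frac{2\ii}{j-l+2\ii}\,I_b=2\int_0^\infty e^{-2u}e^{\ii(j-l)u}\,du\cdot I_b .
\]
Splitting the integral into periods of length $2\pi$ and using Parseval's identity
shows that $cI\preceq R\preceq CI$ for absolute constants $c,C>0$. For $\gamma>0$
define
\[
Y_\gamma=K(K^*QK+\gamma R)^{-1}K^*X .
\]
By the push-through identity, $Y_\gamma=\big(Q+\gamma(KR^{-1}K^*)^{-1}\big)^{-1}X$.
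Therefore
\[
\|Y_\gamma-Q^{-1}X\|\le\gamma\,\|Q^{-1}\|^2\,\|R\|\,\sigma_n(K)^{-2}\,\|X\| .
\]
So some $\gamma=2^{-O^*(m)}$ gives the required accuracy, and it remains to compute
$Y_\gamma$.

\emph{Structure.} Let a bar denote conjugation of coefficients. Partial fractions give
\[
\bar\phi_j\phi_l=\frac{\psi\bar\phi_j-\bar\psi\phi_l}{j-l+2\ii}.
\]
Put $F_l=G^\T\phi_l(A)\bar\psi(A)QG-\ii\gamma I_b$. Then the $(j,l)$ block of
$K^*QK+\gamma R$ is $(F_j^*-F_l)/(j-l+2\ii)$. In other words,
\[
K^*QK+\gamma R=\cM(E),\qquad\text{where }E_j=[F_j^*\ \ I_b].
\]

\emph{Cost.} By (F2), all the blocks $\phi_l(A)\bar\psi(A)QG$ and $\bar\phi_j(A)X$
are obtained in $O^*(m)$ Krylov steps. Applying $G^\T$ to their $O^*(n)$ columns
takes $O^*(n^2)$ arithmetic operations. So $E$ and $K^*X$ can be computed to any
accuracy $2^{-O^*(m)}$ in $O^*(Nnm)$ bit operations.

The eigenvalues of $\cM(E)$ lie between $c\gamma$ and $2^{O^*(m)}$. If the error in
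$E$ is small enough, the same holds for the computed $E$, up to a factor of two.
That error changes the solution by at most $2^{O^*(m)}$ times its size.
Lemma~\ref{lem:cauchy} with $\log\kappa=O^*(m)$, applied to $b$ columns at a time,
now gives $\cM(E)^{-1}K^*X$ in $O^*(m^2s^\omega)$ bit operations.

Call the block rows of this solution $C_1,\dots,C_m$. Then
$Y_\gamma=\sum_j\phi_j(A)GC_j$. By (F1) and (F2), forming this sum costs $O^*(Nnm)$
and loses $O^*(m)$ further bits.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The small dense problems are handled by a known algorithm.

\begin{imported}[Dense Hermitian eigensolver \cite{Shah24}; see also \cite{BGKS23}]
\label{imp:dense}
Given a Hermitian $H\in\C^{w\times w}$ with $\|H\|\le1$ and $\mu\in(0,1)$, a
randomized algorithm uses $w^\omega\polylog(w/\mu)$ bit operations and returns $Z$
and a real diagonal $\Theta$ such that, with probability at least $1/2$,
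$\|H-Z\Theta Z^*\|\le\mu$ and $\|Z^*Z-I\|\le\mu$.
\end{imported}

The output can be checked by matrix multiplication, so $O(\ell)$ repetitions make
the failure probability negligible. Let $\mu=2^{-O(\ell)}$ be sufficiently small.

\medskip\noindent\textbf{The probe.}
Let $X\in\{\pm1\}^{n\times w}$ be uniformly random, with $w=C(s+\ell)$ for a large
constant $C$. Consider the dyadic subintervals of $[-1,1]$ of length at least $g$.
There are $2^{O(\ell)}$ of them, and no eigenvalue is an endpoint. With probability
at least $1-\eta/4$, each such interval $I$ satisfies:
\begin{itemize}
\item[(a)] $\frac12wn_I\le\|P_IX\|_F^2\le2wn_I$.
\item[(b)] If $n_I\le8s$, then $P_IX/\sqrt w$ has $n_I$ singular values in
$[\frac12,2]$, and the others are zero.
\end{itemize}
Indeed, each statement fails with probability at most $2e^{-cw}$. This follows from
the Hanson--Wright inequality for (a), and from the singular value bound for
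matrices with independent isotropic subgaussian rows for (b)
\cite[Theorems 6.2.1 and 4.6.1]{Ver18}.

\medskip\noindent\textbf{Slicing the spectrum.}
Start from $[-1,1]$ and proceed level by level. Bisect $I$ if the computed value of
$\|P_IX\|_F^2$, which is accurate to within $1$, exceeds $3ws$. Otherwise call $I$ a
leaf. By (a), a bisected interval has $n_I>s$ and a leaf has $n_I\le8s$.

An interval of length $g$ contains at most one eigenvalue, so there are $O(\ell)$
levels. The intervals on one level have disjoint interiors, so at most $m$ of them
are bisected. One call to Lemma~\ref{lem:project} computes $P_{[a,1]}X$ for all their
midpoints $a$. Subtraction then gives $P_IX$ for all the new intervals. The total
cost is $O^*(Nnm+m^2s^\omega)$. The result is a partition of $[-1,1]$ into $O(m\ell)$
leaves, each with a matrix $Y_I$ within $\mu$ of $P_IX/\sqrt w$.

\medskip\noindent\textbf{Diagonalizing each slice.}
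Apply Imported Theorem~\ref{imp:dense} to $Y_I^*Y_I$, after scaling by a constant. By
(b), exactly $n_I$ of the computed eigenvalues exceed $1/8$. Let $\Theta_I$ and $Z_I$
hold these eigenvalues and their vectors, and set $Q_I=Y_IZ_I\Theta_I^{-1/2}$. Then
\[
\|Q_I^*Q_I-I\|=O(\mu)\qquad\text{and}\qquad\|Q_I-P_IQ_I\|=O(\mu).
\]
So $Q_I$ is within $O(\mu)$ of an orthonormal basis for the range of $P_I$, which is
an invariant subspace of $A$. Diagonalize $Q_I^*AQ_I$ to obtain $Z_I'$ and
$\Lambda_I$. The matrix $U_I=Q_IZ_I'$ is again within $O(\mu)$ of an orthonormal
basis for that subspace, and $\|AU_I-U_I\Lambda_I\|=O(\mu)$.

This stage uses numbers of only $O^*(1)$ bits. Each leaf needs $O^*(m)$ products of
$w\times w$ matrices, for a total of $O^*(m^2s^\omega)$. There are also $n$ products
with $A$.

\medskip\noindent\textbf{Putting it together.}
The invariant subspaces of the leaves are mutually orthogonal and span the whole
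space. So concatenating the $U_I$ and the $\Lambda_I$ gives a square $U$ and a
diagonal $\Lambda$ with $\|U^*U-I\|$ and $\|AU-U\Lambda\|$ both $O(n\mu)$.

By \eqref{eq:generic}, each column of $U$ is within $O(\mu/g)$ of a real unit
eigenvector times a phase. Divide it by the phase of its largest entry and take the
real part. The result is within $O(\sqrt n\,\mu/g)$ of a real unit eigenvector. For
small enough $\mu$, both bounds of the theorem hold with error $\eta/4$, which is
what Appendix~\ref{app:perturb} requires.

The perturbation, the starting block, the probe and the dense solver each fail with
probability at most $\eta/4$. Finally, $m^2s^\omega=O(n^\omega m^{2-\omega})$. \qed

\section{Additional Applications of Main Result}

\subsection{Singular Value Decomposition}\label{sec:svd}

\begin{corollary}\label{cor:svd}
Let $A\in\R^{n\times d}$ have $\|A\|\le1$ and product cost $N$. For every
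$\eta\in(0,\frac12)$ and $1\le m\le d$, a randomized algorithm uses
$O^*(Ndm+d^\omega m^{2-\omega})$ bit operations and returns $U$, $V$ and a positive
diagonal $\Sigma$, of order at most $d$, such that with probability at least $1-\eta$,
\[
\|A-U\Sigma V^\T\|\le\eta,\qquad\|U^\T U-I\|\le\eta,\qquad\|V^\T V-I\|\le\eta .
\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to $A^\T A$ with accuracy $\eta'=c\eta^3$, for a small
constant $c$. Split the computed eigenvectors as $[V\ V']$, where $V$ holds those
with computed eigenvalue at least $\eta^2/16$. Let $\Sigma^2$ hold these eigenvalues,
and compute $U=AV\Sigma^{-1}$ with at most $d$ more products.

We have $\|V^\T A^\T AV-\Sigma^2\|=O(\eta')$, so $\|U^\T U-I\|=O(\eta'/\eta^2)$.
Likewise $\|AV'\|^2\le\eta^2/16+O(\eta')$. Since $U\Sigma V^\T=AVV^\T$, we get
$\|A-U\Sigma V^\T\|\le\|AV'V'^\T\|+O(\eta')\le\eta$.
\end{proof}

The output is within $O(\eta)$ of the exact SVD of a nearby matrix. By the triangle
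inequality, its rank-$k$ truncation is optimal up to an additive $O(d\eta)$. This
holds for every $k$ and every Schatten norm simultaneously.

For a square matrix with $N=O(n)$ and polynomial condition number, we therefore
obtain in $O(n^{2.271})$ bit operations its Schatten norms and the logarithm of its
absolute determinant, to accuracy $1/\poly(n)$. Applying $V\Sigma^{-1}U^\T$ to a
vector solves a linear system, which recovers the bound of \cite{Nie22}.

\subsection{Spectral Norm Low-Rank Approximation}\label{sec:lra}

If only $k$ vectors and relative error $1+\varepsilon$ are needed, the dimension in
Corollary~\ref{cor:svd} can be replaced by $k$.

\begin{corollary}\label{cor:lra}
Let $A\in\R^{n\times d}$ have $\|A\|\le1$ and product cost $N$, and let $\kappa$ be
given with $\sigma_{k+1}(A)\ge1/\kappa$. For $\varepsilon,\eta\in(0,\frac12)$, a
randomized algorithm uses
\[
\big(Nk+k^2N^{(\omega-2)/(\omega-1)}\big)\cdot
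\poly\big(\varepsilon^{-1}\log(N\kappa/\eta)\big)
\]
bit operations and returns $Q\in\R^{n\times k}$. With probability at least $1-\eta$,
we have $\|Q^\T Q-I\|\le\eta$, and the orthogonal projector $P$ onto the span of $Q$
satisfies
\[
\|A-PA\|\le(1+\varepsilon)\,\sigma_{k+1}(A).
\]
\end{corollary}

\begin{proof}
Let $V_k$ hold the top $k$ right singular vectors of $A$. Apply
Lemma~\ref{lem:transfer} in dimension $d$, with $\cK(G)=V_k^\T G$ and $G_0=V_k$, and
round the parameters. With probability at least $1-\eta/2$, this gives a fast matrix
$G$ with $O^*(k)$ columns such that $\|G\|$ and $1/\sigma_k(V_k^\T G)$ are both at
most $\Gamma=2^{O(\ell^3)}$.

Let $H=(AA^\T)^rA$ with $r=O(\ell^3/\varepsilon)$, and put
$\beta=\sigma_{k+1}(H)\ge\kappa^{-(2r+1)}$. The matrix $HG/\Gamma$ has product cost
$O^*(rN)$. Apply Corollary~\ref{cor:svd} to it, with accuracy
$c\eta\kappa^{-(2r+1)}\Gamma^{-2}$ and with $m=\lceil k/N^{1/(\omega-1)}\rceil$. This
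has the stated cost. Since $\sigma_k(HG)\ge\beta/\Gamma$, at least $k$ singular
vectors are returned. Let $Q$ hold the top $k$ left ones. Then
\[
\|(I-P)HG\|\le\sigma_{k+1}(HG)+\beta\Gamma\le2\beta\Gamma .
\]

Let $H_k=HV_kV_k^\T$, so that $\|H-H_k\|=\beta$ and
$H_k=H_kG(V_k^\T G)^+V_k^\T$. It follows that
\[
\|(I-P)H\|\le\beta+\|(I-P)H_kG\|\,\Gamma\le\beta+3\beta\Gamma^2 .
\]
Finally, $\|(I-P)A\|^{2r+1}\le\|(I-P)H\|$ for every orthogonal projector $P$
\cite[Proposition 8.6]{HMT11}. Hence
$\|A-PA\|\le(1+3\Gamma^2)^{1/(2r+1)}\sigma_{k+1}(A)\le(1+\varepsilon)\sigma_{k+1}(A)$.
\end{proof}

For $N=O(n)$, constant $\varepsilon$ and polynomial $\kappa$, the bound is
polynomially smaller than $nk^{\omega-1}$ for every $k=n^{\Omega(1)}$. When
$k\le N^{1/(\omega-1)}$ it is nearly linear in the size $nk$ of the output. In that
range $m=1$ and a dense eigensolver suffices. Theorem~\ref{thm:main} is what gives
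the bound for larger $k$.

We leave open whether a nonsymmetric sparse matrix can be diagonalized as quickly,
and whether the exponent in Theorem~\ref{thm:main} can be lowered. By
Section~\ref{sec:svd}, lowering it would also give a faster solver for sparse linear
systems.

\appendix

\section{Reduction to Separated Eigenvalues}\label{app:perturb}

We follow \cite{MMM24}, and add a random shift.

\begin{imported}[Minami \cite{Min96}, as stated in \cite{MMM24}]
Let $A\in\R^{n\times n}$ be symmetric, and let $D$ be diagonal with i.i.d.\ entries
of density at most $\rho$. For every interval $I$, the probability that $A+D$ has at
least two eigenvalues in $I$ is at most $C(\rho|I|n)^2$, for an absolute constant $C$.
\end{imported}

Let the entries of $D$ be uniform on $[-\eta/8,\eta/8]$. Let $g$ be the largest power
of two below $c\eta^3/n^2$, for a small constant $c$. Cover $[-2,2]$ by $O(1/g)$
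intervals of length $8g$, so that any two points within $4g$ lie in a common
interval. By a union bound, all gaps of $A+D$ exceed $4g$, except with probability
$O(gn^2/\eta^2)\le\eta/8$.

Let $A'=\frac12(A+D)+\tau I$, where $\tau$ is uniform on $[0,g]$. Its gaps exceed
$2g$. Its eigenvalues are all at distance at least $2g^2$ from $g\mathbb Z$, except
with probability $4ng\le\eta/8$. After rounding $D$ and $\tau$ to $O(\ell)$ bits, $A'$
satisfies \eqref{eq:generic} and has product cost $O(N)$. Since
$\|2A'-A\|\le\eta/2$, a decomposition $U\Lambda U^\T$ of $A'$ with error $\eta/4$
gives a decomposition $U(2\Lambda)U^\T$ of $A$ with error $\eta$.

\section{Proof of Lemma~\ref{lem:network}}\label{app:network}

Let $n'=2^h$ be the smallest power of two that is at least $2n$. A \emph{layer} is an
$n'\times n'$ matrix $\diag(\alpha)+\diag(\beta)\Pi$, where $\Pi$ is a fixed
permutation matrix and $\alpha,\beta\in[-1,1]^{n'}$ are parameters. A layer has norm
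at most $2$, and its transpose is also a layer. We define $G(\xi)$ as the top left
$n\times s$ corner of a product of $L=O(h)$ layers with separate parameters. Items 1
and 2 are then immediate. We must choose the fixed permutations so that item 3 holds.

Call a $0/1$ matrix with exactly one $1$ in each row a \emph{selection}. Given a
matrix with at most $n'$ nonzero entries, list them, padding the list with zero
values to length $n'$. The matrix equals $S_1^\T\diag(v)S_2$, where $v$ holds the
values, and the selections $S_1$ and $S_2$ record their rows and columns. So it
suffices to realize all selections with one fixed sequence of $O(h)$ layers.

A Bene\v s network consists of $2h-1$ layers and realizes every permutation
\cite{Ben64}. Given a selection, sort its outputs by the input that they copy, so
that the copies of each input form a consecutive run. First use a Bene\v s network to
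send each required input to the first position of its run. Then use $h$ layers whose
permutations are the cyclic shifts by $2^i$, for $i=0,\dots,h-1$. In layer $i$, a
position whose offset in its run lies in $[2^i,2^{i+1})$ copies the position $2^i$
places earlier. All other positions keep their values. This fills every run. A second
Bene\v s network undoes the sorting. \qed

\section{Proof of Lemma~\ref{lem:cauchy}}\label{app:cauchy}

\noindent\textbf{Algebra.}
Let $M=\cM(E)$, and let $D$ be block diagonal with blocks $(j+\ii)I_b$. Equation
\eqref{eq:cauchy} is equivalent to $DM-MD^*=EJE^*$. With $W=M^{-1}E$, multiplying by
$M^{-1}$ on both sides gives
\begin{equation}\label{eq:inverse}
M^{-1}D-D^*M^{-1}=WJW^*,\qquad\text{that is,}\qquad
(M^{-1})_{jl}=\frac{W_jJW_l^*}{l-j+2\ii}.
\end{equation}

Matrices of the forms \eqref{eq:cauchy} and \eqref{eq:inverse}, and their contiguous
block submatrices, can be applied quickly to $O(b)$ columns. For example,
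\[
(MZ)_j=E_jJ\sum_l\frac{E_l^*Z_l}{j-l+2\ii}
\]
requires $O(m)$ matrix products of order $O(b)$, and $O(b^2)$ scalar convolutions of
length $O(m)$. With $B$-bit numbers this costs $mb^\omega B$, up to logarithmic
factors. It therefore suffices to compute $W$.

Split the block indices into two consecutive halves, written with superscripts. Let
$S=M^{22}-M^{21}(M^{11})^{-1}M^{12}$ be the Schur complement. Block elimination gives
\begin{equation}\label{eq:recursion}
\begin{aligned}
V&=(M^{11})^{-1}E^1, &\qquad E'&=E^2-M^{21}V,\\
W^2&=S^{-1}E', &\qquad W^1&=V-(M^{11})^{-1}M^{12}W^2 .
\end{aligned}
\end{equation}
Clearly $M^{11}=\cM(E^1)$. The lower right block of $M^{-1}$ is $S^{-1}$. Taking the
lower right block of \eqref{eq:inverse} and multiplying by $S$ on both sides shows
that $S=\cM(SW^2)=\cM(E')$.

So $V$ and $W^2$ are the solutions of two instances of half the size. The other
operations in \eqref{eq:recursion} are fast products, with $(M^{11})^{-1}$ applied
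through $V$ as in \eqref{eq:inverse}. In the base case there is a single $b\times b$
positive definite block, which we invert directly. The recursion has depth
$h=\lceil\log_2m\rceil$, and its total cost is $mb^\omega B$ up to logarithmic factors.

\medskip\noindent\textbf{Precision.}
Let $u$ be the absolute rounding error. We measure the error of each call against the
exact solution for the input that it actually receives. Say that a call at depth $i$
is \emph{valid} if the eigenvalues of its matrix lie in $[(2^i\kappa)^{-1},2^i\kappa]$
and its input has norm at most $\kappa^{5i+1}$. The top call is valid. Since
$2^h\le\kappa$, all exact quantities in a valid call have norm at most
$\Xi=\kappa^{O(h+1)}$.

Let $e_i$ be the largest error of a valid call at depth $i$. In the base case,
recursive inversion of a positive definite matrix has error $\Xi^{\polylog(b)}u$
\cite{DDH07}. Now consider a valid call that is not a base case, at depth $i$.

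Its first recursive call is valid, because $M^{11}$ is a principal submatrix of $M$.
So the computed $E'$ has error $\Xi^{O(1)}(e_{i+1}+u)$. Since $\cM$ is a quadratic
map, the Hermitian matrix that it defines is within $\Xi^{O(1)}(e_{i+1}+u)$ of $S$.
The eigenvalues of $S$ lie between the extreme eigenvalues of $M$, and
$\|E'\|\le(1+\kappa^4)\|E\|$. Hence the second call is also valid, provided that
$e_{i+1}+u\le\Xi^{-C}$ for a large constant $C$.

The exact solution of the second call differs from $W^2$ by $\Xi^{O(1)}(e_{i+1}+u)$,
and the call adds an error of at most $e_{i+1}$. Forming $W^1$ takes a constant
number of further products. Altogether,
\[
e_i\le\Xi^{O(1)}(e_{i+1}+u),\qquad\text{and so}\qquad e_0\le\Xi^{\polylog(mb)}\,u .
\]
Choosing $B=\log\kappa\cdot\polylog(mb)$ bits meets the proviso at every depth. It
also makes the error in $W$ small enough that applying \eqref{eq:inverse} to $Z$ gives
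$M^{-1}Z$ to within $1/\kappa$. \qed

\end{document}
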